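\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{out}{Outline}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\can}{\mu_{\mathrm{can}}}
\newcommand{\hh}{\hat h}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\val}{val}

\begin{document}
\title[A linear Manin--Mumford bound]{Fluctuations of divisors and a linear Manin--Mumford bound over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use random spanning trees to count points of small height on a curve over a function field. A non-isotrivial curve of genus $g\ge 2$ has at most $18g+78$ torsion points in any Abel--Jacobi embedding. The previous bound was quadratic in $g$, and linear growth is best possible. In characteristic zero, if the Jacobian has potentially good reduction everywhere, the optimal bound is exactly $2g+2$. We also show that the best constant in Zhang's inequality for metrized graphs tends to $1/6$.
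\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Electrical networks enter arithmetic geometry through bad reduction. A degenerate fiber in a family of curves determines a graph, and the correction which that fiber makes to the height of a divisor is the power dissipated by a current in the graph. In the 1990s, Zhang built an intersection theory on this observation. It converts certain Diophantine questions into inequalities for networks.

The question treated here is how many torsion points a curve can contain. Let $k$ be an algebraically closed field and let $F=k(B)$ be the function field of a smooth projective curve $B$ over $k$. Let $C$ be a smooth, projective, geometrically connected curve over $F$ of genus $g\ge2$, with Jacobian $J$. We assume throughout that $C$ is \emph{non-isotrivial}, i.e., that $C_{\bar F}$ has no model over $k$. A divisor $D$ of degree one on $C_{\bar F}$ determines an embedding
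\[
C(\bar F)\to J(\bar F),\qquad P\mapsto P-D .
\]
We call $P$ a \emph{torsion point} if its image has finite order. The Weierstrass points of a hyperelliptic curve show that the number of torsion points can grow linearly with $g$. The best upper bound known to us is quadratic. We will show that linear growth is the truth.

Here is the mechanism. A set of $s$ points of $C$ specializes, at each place of $F$, to a $0$-cycle on the reduction graph $\Gamma$. If the points are torsion, the values of the Green function of $\Gamma$ at pairs of them must be negative on average. The usual way to limit this negativity costs the largest diagonal value of the Green function for each point. We instead compare the $0$-cycle with a suitable mean distribution, and measure the fluctuation by the current that carries one to the other. The cost per point then becomes the \emph{average} diagonal value, and this saves a factor of order $g$.

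Two invariants govern the result. One is the total length $\ell(\Gamma)$, and the other is Zhang's invariant $\varphi(\Gamma)$, recalled in \S\ref{sec:prelim}. Set
\begin{equation}\label{eqn:cg}
c_g:=\inf_\Gamma \frac{\varphi(\Gamma)}{\ell(\Gamma)},
\end{equation}
where $\Gamma$ ranges over the polarized metrized graphs of genus $g$ and positive length.

\subsection{Motivation and related work}

The Manin--Mumford conjecture was proved by Raynaud \cite{Ra}. For complex curves, a bound that depends only on the genus is due to K\"uhne \cite{Ku}; see also Yuan \cite{Yu}. Over function fields, Looper, Silverman and Wilms \cite{LSW} proved the explicit bound
\[
16g^2+32g+124
\]
in every characteristic, together with a count of the same order for points of small height. Theirs is the closest work to ours. Our global argument follows their scheme, which combines Zhang's pairing, the Hodge index theorem, and a lower bound of Elkies type for sums of Green functions. It is the last ingredient that we replace.

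Zhang \cite{Zh2} conjectured that $c_g>0$, and showed that this implies an effective Bogomolov conjecture over function fields. Faber \cite{Fa} verified it for $g\le4$. Cinkir \cite{Ci1} proved it in general, with a lower bound tending to $1/14$. The asymptotic value of $c_g$ has, as far as we know, remained undetermined. Two recent results concern neighboring invariants. Wang \cite{Wa} proved the Baker--Rumely conjecture on the tau constant, and Wilms \cite{Wi2} gave a uniform lower bound for the archimedean analog of $\varphi$. We use neither.

Our point of view has a parallel in the work of Catanzaro, Chernyak and Klein \cite{CCK1,CCK2} on the random motion of cellular cycles. There, the orthogonal splitting of the boundary operator is the Boltzmann average of the splittings attached to spanning trees, and currents become quantized when a single tree carries the average. For graphs the averaging formula is Kirchhoff's. We use the average to obtain the local structure of the resistance function. The quantization resembles the integrality that gives an exact answer when the reduction graphs are trees.

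\subsection{Statement of results}

Let $\epsilon=1$ if $k$ has characteristic zero, and let $\epsilon=2$ otherwise. Set
\[
N_g:=\epsilon\,(2g+1)\Bigl(1+\frac1{4c_g}\Bigr).
\]

\begin{bigthm}[Linear Bound]\label{big:torsion}
For every $D$, the curve $C$ has at most $N_g$ torsion points. Moreover,
\[
N_g\le \epsilon\,(9g+39)\quad\text{for all } g\ge2,
\]
and $N_g=5\epsilon g+O(1)$ as $g\to\infty$.
\end{bigthm}

Theorem \ref{big:torsion} is the main result. It implies that a complex curve which cannot be defined over $\bar\Q$ has at most $9g+39$ torsion points (Corollary \ref{cor:complex}).

Let $\hh$ be the N\'eron--Tate height and let $\omega_a^2>0$ be the self-intersection of the admissible dualizing sheaf. Zhang \cite{Zh1} showed that the essential minimum of $\hh(P-D)$ is at least $\omega_a^2/(4g-4)$. The count remains linear up to any fixed fraction of that threshold.

\begin{bigthm}[Small Points]\label{big:small}
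For every $D$ and every $0<\eta\le1$,
\[
\#\Bigl\{P\in C(\bar F) : \hh(P-D)\le(1-\eta)\frac{\omega_a^2}{4g-4}\Bigr\}\le\frac{N_g+g}{\eta}.
\]
\end{bigthm}

The asymptotic formula for $N_g$ comes from the next result, which shows that $c_g=\frac16-\Theta(1/g)$.

\begin{bigthm}[Zhang's Constant]\label{big:phi}
For all $g\ge2$,
\[
\frac16-\frac{34}{g}\;\le\; c_g\;\le\;\frac{g(g-1)}{6(g+1)^2}.
\]
\end{bigthm}

When every reduction graph is a tree, integrality removes all of the slack.

\begin{bigthm}[Quantization]\label{big:quant}
Assume that $k$ has characteristic zero and that $J$ has potentially good reduction at every place. Then $C$ has at most $2g+2$ torsion points for every $D$.
\end{bigthm}

\begin{rem}
Without the hypothesis on $J$, we determine the order of growth but not the leading coefficient. In characteristic zero the latter lies between $2$ and $5$. Our results say nothing about curves over number fields.
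\end{rem}

\subsection{An example}

If $C$ is hyperelliptic and $D$ is a ramification point of the double cover, then every ramification point has order dividing two. Let $F=k(t)$ and choose distinct $a_i\in k$. In characteristic different from two, the curve
\[
y^2=(x-t)\prod_{i=1}^{2g}(x-a_i)
\]
has $2g+2$ such points. In characteristic two, for $g\ge3$, the curve $y^2+y=(x-t)^{-1}+\sum_{i=1}^g(x-a_i)^{-1}$ has $g+1$ of them. Both curves are non-isotrivial, since the branch locus has a non-constant cross-ratio. So Theorem \ref{big:torsion} has the right order in every characteristic. Theorem \ref{big:quant} is sharp as stated.

\begin{bigthm}\label{big:ex}
Let $k$ have characteristic zero and let $g\ge2$. There are $F$, $C$ and $D$ satisfying the hypotheses of Theorem \ref{big:quant} for which $C$ has exactly $2g+2$ torsion points.
\end{bigthm}

\begin{out}
Section \ref{sec:prelim} fixes notation and states the results that we quote. In section \ref{sec:trees} we describe the resistance function by means of a random spanning tree. Section \ref{sec:fluct} contains the fluctuation identity. Theorem \ref{big:phi} is proved in section \ref{sec:ground}, and Theorems \ref{big:torsion} and \ref{big:small} in section \ref{sec:count}. Section \ref{sec:quant} treats Theorem \ref{big:quant}, and section \ref{sec:example} constructs the curves of Theorem \ref{big:ex}.
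\end{out}

\section{Preliminaries}\label{sec:prelim}

\subsection{Metrized graphs}

A \emph{metrized graph} $\Gamma$ is a finite connected graph in which each edge $e$ is identified with an interval of length $\ell_e>0$. We write $\ell=\sum_e\ell_e$, and $\val(x)$ for the valence of $x$. We subdivide edges freely, so that there are no loops and any given finite set of points consists of vertices. A single point is allowed, in which case all the invariants below vanish.

Functions on $\Gamma$ are continuous and piecewise polynomial. Measures are finite sums of point masses and piecewise polynomial densities, possibly signed. The Laplacian of $u$ is the measure
\[
\Delta u=-u''\,dx-\sum_x(\text{sum of the outgoing slopes of $u$ at $x$})\,\delta_x ,
\]
so that $\int w\,\Delta u=\int w'u'\,dx$.

Each measure $\sigma$ of total mass zero has a potential $u_\sigma$, unique up to a constant, with $\Delta u_\sigma=\sigma$. Orient the edges and define the \emph{current}
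\[
\A\sigma:=u_\sigma'\in L^2(\Gamma,dx).
\]
Then $\langle\A\sigma,\A\sigma'\rangle=\int u_\sigma\,d\sigma'$. If $\sigma$ is supported on the vertices, then $\A\sigma$ is a cellular $1$-chain with boundary $\sigma$. It is orthogonal to the cycles, so it has the least norm among chains with that boundary. The \emph{resistance} between two points is $r(x,y)=\|\A(\delta_x-\delta_y)\|^2$.

\subsection{Green functions}

The \emph{Green function} of a probability measure $\rho$ is
\[
G_\rho(x,y):=\langle\A(\delta_x-\rho),\A(\delta_y-\rho)\rangle .
\]
As a function of $y$, it is the potential of $\delta_x-\rho$ whose $\rho$-mean is zero. For $\sigma$ of mass zero we have $\iint G_\rho\,d\sigma\,d\sigma=\|\A\sigma\|^2$. Also,
\begin{equation}\label{eqn:rG}
r(x,y)=G_\rho(x,x)+G_\rho(y,y)-2G_\rho(x,y).
\end{equation}
Define the \emph{variance} $\Var(\rho):=\int G_\rho(x,x)\,d\rho(x)$. Integration of \eqref{eqn:rG} gives
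\begin{equation}\label{eqn:diag}
G_\rho(x,x)=\int r(x,y)\,d\rho(y)-\Var(\rho),\qquad \Var(\rho)=\frac12\iint r\,d\rho\,d\rho .
\end{equation}
When $\rho=\delta_p$ we write $G_p$. Then $G_p(x,x)=r(p,x)$, and $G_p\ge0$ by the maximum principle.

\subsection{Polarizations}

Let $R_e\in(0,\infty]$ be the resistance between the endpoints of $e$ in $\Gamma-e$. The \emph{canonical measure} of Chinburg and Rumely \cite{CR} is
\[
\can=\sum_x\Bigl(1-\frac{\val(x)}2\Bigr)\delta_x+\sum_e\frac{dx|_e}{\ell_e+R_e}.
\]
It is a signed measure of total mass one.

A \emph{polarization} assigns an integer $q(x)\ge0$ to each vertex, in such a way that
\[
K:=\sum_x\bigl(\val(x)-2+2q(x)\bigr)\delta_x
\]
is non-negative. The \emph{genus} is $g=b_1(\Gamma)+\sum_xq(x)$, and we assume $g\ge2$. The mass of $K$ is $\kappa:=2g-2$. The \emph{admissible measure} is the probability measure
\begin{equation}\label{eqn:mu}
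\mu:=\frac1g\Bigl(\can+\frac12K\Bigr).
\end{equation}

\begin{defn}[Zhang \cite{Zh2}]\label{defn:phi}
For a polarized metrized graph,
\[
\varphi(\Gamma):=-\frac\ell4+\frac14\int G_\mu(x,x)\,\bigl((10g+2)\,d\mu-dK\bigr).
\]
\end{defn}

\begin{thm}[Cinkir {\cite[Thm.~2.11]{Ci1}}]\label{thm:cinkir}
We have $c_2\ge\frac1{27}$ and $c_3>\frac1{20}$. For $g\ge4$,
\[
c_g\ge\frac{(g-1)^2}{2g(7g+5)}.
\]
\end{thm}

\subsection{The admissible pairing}

Under a finite extension of $F$, both $\hh$ and $\omega_a^2$ are multiplied by the degree. We may therefore assume that $C$ has semistable reduction and that any given finite set of points is $F$-rational.

For a closed point $v\in B$, let $\Gamma_v$ be the dual graph of the fiber of the minimal regular model over $v$, with edges of length one. It is polarized by the geometric genera of the components and has genus $g$. Write $G_v$ for the Green function of its admissible measure. A point $P\in C(F)$ specializes to a vertex $x_v(P)$. Set $\varphi(C):=\sum_v\varphi(\Gamma_v)$.

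Each $P\in C(F)$ defines an admissible line bundle, also denoted by $P$, and $\omega_a$ denotes the admissible dualizing sheaf.

\begin{thm}[Zhang \cite{Zh1}]\label{thm:pairing}
There is a symmetric bilinear pairing on admissible line bundles with the following properties.
\begin{enumerate}
\item If $L$ has degree zero, then $(L,L)=-\hh(L)$. Here $\hh$ is the N\'eron--Tate height, a non-negative quadratic form on $J(\bar F)\otimes\Q$.
\item $(P,P)=-(\omega_a,P)$.
\item If $P\ne Q$, then $(P,Q)=i(P,Q)+\sum_vG_v(x_v(P),x_v(Q))$, where $i(P,Q)\ge0$ is the intersection number of the corresponding sections.
\end{enumerate}
\end{thm}

The next inequality is a consequence of the Hodge index theorem. It is due to Zhang \cite[\S1.4]{Zh2} in characteristic zero. In arbitrary characteristic it is proved in \cite{LSW}, following Wilms \cite{Wi1}.

\begin{thm}\label{thm:hodge}
With $\epsilon$ as in the introduction, $\omega_a^2:=(\omega_a,\omega_a)$ satisfies
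\[
\varphi(C)\le\epsilon\,\frac{2g+1}{2g-2}\,\omega_a^2 .
\]
\end{thm}

\begin{rem}\label{rem:positive}
We always have $\omega_a^2>0$. If some fiber is singular, this follows from Theorems \ref{thm:cinkir} and \ref{thm:hodge}. Otherwise $\omega_a^2$ is the self-intersection of the relative dualizing sheaf, which is positive for a non-isotrivial family \cite{Sz}.
\end{rem}

\section{The random spanning tree}\label{sec:trees}

The results of this section are known. We derive them from the tree average, in the form in which they will be needed.

\subsection{Kirchhoff's formula}

Let $T$ be a random spanning tree of $\Gamma$, chosen with probability proportional to
\[
\prod_{e\in T}\ell_e^{-1},\qquad\text{or equivalently to}\qquad\prod_{e\notin T}\ell_e .
\]
For a $0$-chain $\sigma$ of mass zero, let $\varsigma_T(\sigma)$ be the unique $1$-chain in $T$ with boundary $\sigma$.

\begin{thm}[Kirchhoff; cf.\ {\cite[\S3]{CCK2}}]\label{thm:kirchhoff}
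$\A\sigma=\E[\varsigma_T(\sigma)]$.
\end{thm}

Fix a vertex $p$. Every other vertex has a \emph{parent edge}, namely the first edge of its path to $p$ in $T$. Let $e$ be an edge with endpoints $x$ and $y$. Let $\alpha$ be the probability that $e$ is the parent edge of $y$, let $\beta$ be the probability that it is the parent edge of $x$, and let $\gamma$ be the probability that $e\notin T$. Then $\alpha+\beta+\gamma=1$.

\begin{lem}\label{lem:edge}
Set $j=G_p(x,y)$.
\begin{enumerate}
\item $r(p,y)=j+\alpha\ell_e$ and $r(p,x)=j+\beta\ell_e$. Also $\gamma=\ell_e/(\ell_e+R_e)$.
\item If $z\in e$ is at distance $t$ from $x$ along $e$, then
\[
r(p,z)=r(p,x)+(1-2\beta)t-\gamma t^2/\ell_e .
\]
\item $\gamma j\ge\alpha\beta\ell_e$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The chain $\varsigma_T(\delta_y-\delta_p)$ is the path from $p$ to $y$. It contains $e$ exactly when $e$ is the parent edge of $y$, and then it runs from $x$ to $y$. By Theorem \ref{thm:kirchhoff}, the potential $G_p(\cdot,y)$ has slope $\alpha$ on $e$ in that direction. This gives the first formula, and the second is symmetric. Now \eqref{eqn:rG} gives $r(x,y)=(1-\gamma)\ell_e$. Comparison with the parallel law $r(x,y)^{-1}=\ell_e^{-1}+R_e^{-1}$ gives the value of $\gamma$.

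(2) Subdivide $e$ at $z$. The random tree of the subdivided graph is obtained from $T$ as follows. If $e\in T$, keep both pieces of $e$. Otherwise omit one piece, chosen with probability proportional to its length. So the piece $[x,z]$ is the parent edge of $z$ with probability $\alpha+\gamma(1-t/\ell_e)$, and of $x$ with probability $\beta$. Apply (1) to this piece.

(3) If $\gamma=0$, then $e$ is a bridge and $\alpha\beta=0$. Otherwise $\Gamma-e$ is connected. By (1), the restrictions of $G_p(\cdot,y)$ and $G_p(\cdot,x)$ to $\Gamma-e$ have Laplacians
\[
(1-\alpha)\delta_y+\alpha\delta_x-\delta_p\qquad\text{and}\qquad\beta\delta_y+(1-\beta)\delta_x-\delta_p .
\]
Hence $u=(1-\beta)G_p(\cdot,y)-\alpha G_p(\cdot,x)$ has Laplacian $\gamma(\delta_y-\delta_p)$ on $\Gamma-e$. It vanishes at $p$, so it is non-negative there by the maximum principle. Finally, $u(x)=(1-\beta)j-\alpha(j+\beta\ell_e)=\gamma j-\alpha\beta\ell_e$.
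\end{proof}

\subsection{The tau constant}

\begin{cor}[{cf.\ \cite{CR,BR}}]\label{cor:tau}
We have $\Delta\,r(p,\cdot)=2\can-2\delta_p$. There is a number $\tau=\tau(\Gamma)\ge0$ such that, for every $p$,
\begin{equation}\label{eqn:tau}
\int r(p,x)\,d\can(x)=2\tau,\qquad\int\bigl(\partial_xr(p,x)\bigr)^2dx=4\tau .
\end{equation}
\end{cor}

\begin{proof}
On the interior of $e$, the first claim follows from Lemma \ref{lem:edge}(1),(2). At a vertex $x$, the outgoing slope along $e$ is $1-2\beta$. The sum of $\beta$ over the edges at $x$ is $1$ if $x\ne p$ and $0$ if $x=p$. This gives the point masses.

Integration by parts now yields
\[
\int\partial_xr(p,x)\,\partial_xr(p',x)\,dx=2\int r(p,x)\,d\can(x)-2r(p,p').
\]
The left side is symmetric in $p$ and $p'$, so the integral on the right is independent of $p$. Taking $p'=p$ completes the proof.
\end{proof}

\begin{prop}[{cf.\ Cinkir \cite[Thm.~3.9]{Ci1}}]\label{prop:grounded}
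For any metrized graph and any vertex $p$,
\[
\ell\le12\tau+2\sum_x(\val(x)-2)\,r(p,x).
\]
\end{prop}

\begin{proof}
Let $f=r(p,\cdot)$. By Lemma \ref{lem:edge}(2), the function $(f')^2+4\gamma f/\ell_e$ is constant on $e$. Its value at the endpoint $x$ is
\[
(1-2\beta)^2+4\gamma\beta+\frac{4\gamma j}{\ell_e}=1+4\Bigl(\frac{\gamma j}{\ell_e}-\alpha\beta\Bigr)\ge1,
\]
by Lemma \ref{lem:edge}(1),(3). The measure with density $\gamma/\ell_e$ on each edge is $\can+\frac12\sum_x(\val(x)-2)\delta_x$. Integrating over $\Gamma$ and using \eqref{eqn:tau}, we get $\ell\le4\tau+8\tau+2\sum_x(\val(x)-2)f(x)$.
\end{proof}

\section{The fluctuation identity}\label{sec:fluct}

Let $\Gamma$ be polarized of genus $g$. Write $G=G_\mu$ and $\psi(x)=G(x,x)$. By \eqref{eqn:diag} and \eqref{eqn:tau},
\begin{equation}\label{eqn:psi}
\int\psi\,d\can=2\tau-\Var(\mu).
\end{equation}

We compare a $0$-cycle of degree $s$ with the measure $(s-1)\mu+\can$, rather than with $s\mu$. This choice cancels the diagonal terms.

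\begin{prop}\label{prop:fluct}
For any points $x_1,\dots,x_s\in\Gamma$, set
\[
\sigma=\sum_i\delta_{x_i}-(s-1)\mu-\can .
\]
Then
\[
\sum_{i\ne j}G(x_i,x_j)=\|\A\sigma\|^2-(s-1)\Var(\mu)-\tau .
\]
\end{prop}

\begin{proof}
By \eqref{eqn:rG}, $2G(x,y)=\psi(x)+\psi(y)-r(x,y)$. Hence \eqref{eqn:tau} and \eqref{eqn:psi} give
\[
\int G(x,y)\,d\can(y)=\frac{\psi(x)-\Var(\mu)}2
\]
and $\iint G\,d\can\,d\can=\tau-\Var(\mu)$. The measure $\sigma$ has mass zero, and $G$ integrates to zero against $\mu$ in either variable. Therefore
\[
\|\A\sigma\|^2=\sum_{i,j}G(x_i,x_j)-\sum_i\bigl(\psi(x_i)-\Var(\mu)\bigr)+\tau-\Var(\mu).
\]
The terms $\psi(x_i)$ cancel the terms with $i=j$.
\end{proof}

Next we express $\varphi$ through variances. Equivalent formulas appear in \cite{Ci1}. Let $\nu:=K/\kappa$, which is a probability measure.

\begin{lem}\label{lem:phi}
We have
\[
\varphi+\frac\ell4\;=\;2g\Var(\mu)+\tau\;=\;\frac{5g-2}{g}\,\tau+\frac{g-1}{g}\,\kappa\Var(\nu).
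\]
\end{lem}

\begin{proof}
By \eqref{eqn:mu}, $K=2g\mu-2\can$. So \eqref{eqn:psi} gives $\int\psi\,dK=(2g+2)\Var(\mu)-4\tau$. Substitution in Definition \ref{defn:phi} proves the first equality. For the second, \eqref{eqn:mu}, \eqref{eqn:diag} and \eqref{eqn:tau} give
\[
2g^2\Var(\mu)=\iint r\;d\bigl(\can+\tfrac\kappa2\nu\bigr)\,d\bigl(\can+\tfrac\kappa2\nu\bigr)=2\tau+2\kappa\tau+\frac{\kappa^2}2\Var(\nu).\qedhere
\]
\end{proof}

\begin{cor}\label{cor:elkies}
If $s\ge2g+1$, then
\[
\sum_{i\ne j}G(x_i,x_j)\ge-\frac{s-1}{2g}\Bigl(1+\frac1{4c_g}\Bigr)\varphi(\Gamma).
\]
\end{cor}

\begin{proof}
By Lemma \ref{lem:phi},
\[
(s-1)\Var(\mu)+\tau=\frac{s-1}{2g}\Bigl(\varphi+\frac\ell4\Bigr)-\Bigl(\frac{s-1}{2g}-1\Bigr)\tau .
\]
The last term may be dropped, since $\tau\ge0$ and $s-1\ge2g$. Now use $\ell\le\varphi/c_g$ and Proposition \ref{prop:fluct}.
\end{proof}

\section{Random grounding}\label{sec:ground}

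In this section we prove Theorem \ref{big:phi}. Averaging Proposition \ref{prop:grounded} over a ground $p$ with law $\nu$ gives $\ell\le12\tau+4\kappa\Var(\nu)$. Half of the last term is due to the fluctuation of $p$ itself. We reduce this fluctuation by grounding several independent points at once.

\subsection{Identifying vertices}

Let $p_1,\dots,p_n$ be vertices, not necessarily distinct. Let $W$ be the set that they form, and let $\rho=\frac1n\sum_i\delta_{p_i}$. Let $\Gamma_W$ be the metrized graph obtained by identifying $W$ to a single point $*$, and write $r_W$ for its resistance function. For $|W|=2$, the effect on $\tau$ was computed in \cite{Ci2}.

\begin{lem}\label{lem:wire}
We have $r_W(*,x)\le G_\rho(x,x)$ for all $x$, and
\[
\sqrt{12\tau(\Gamma_W)}\le\sqrt{12\tau(\Gamma)}+2\Bigl(\frac{n-1}n\sum_{i=1}^nG_\rho(p_i,p_i)\Bigr)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $H$ be the finite dimensional space of currents $\A\sigma$, where $\sigma$ has mass zero and is supported on $W$. Let $h(x)$ be the orthogonal projection of $\A(\delta_x-\rho)$ onto $H$, and set $f(x)=\|h(x)\|^2$.

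A chain in $\Gamma_W$ with boundary $\delta_x-\delta_*$ is the same thing as a chain in $\Gamma$ with boundary $\delta_x-\rho+\sigma$, for some such $\sigma$. Minimizing the norm gives
\begin{equation}\label{eqn:rW}
r_W(*,x)=G_\rho(x,x)-f(x).
\end{equation}
This proves the first claim.

For $\A\sigma\in H$ we have $\langle h(x),\A\sigma\rangle=u_\sigma(x)-\int u_\sigma\,d\rho$. Thus the $H$-valued function $h$ is continuous and affine on edges, and
\[
\Delta h=\sum_{w\in W}b_w\delta_w,\qquad\text{where}\quad\langle b_w,\A\sigma\rangle=\sigma(\{w\}).
\]
For $w\in W$ we have $h(w)=\A(\delta_w-\rho)$. Hence $f(w)=G_\rho(w,w)$, and
\[
\langle b_w,h(w)\rangle=1-\rho(\{w\})\le\frac{n-1}n .
\]
The product rule gives $\Delta f=2\sum_w\langle b_w,h(w)\rangle\delta_w-2\|h'\|^2dx$, and Cauchy--Schwarz gives $(f')^2\le4f\|h'\|^2$. Consequently,
\[
\int(f')^2dx=\int f\,\Delta f\le2\,\frac{n-1}n\sum_{w\in W}f(w)-\frac12\int(f')^2dx .
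\]
Therefore
\begin{equation}\label{eqn:energy}
\int(f')^2dx\le\frac43\cdot\frac{n-1}n\sum_{i=1}^nG_\rho(p_i,p_i).
\end{equation}

By \eqref{eqn:diag}, the derivative of $x\mapsto G_\rho(x,x)$ is the average of the derivatives of the functions $r(p_i,\cdot)$. By \eqref{eqn:tau}, its $L^2$-norm is at most $2\sqrt{\tau(\Gamma)}$. Also by \eqref{eqn:tau}, the derivative of the left side of \eqref{eqn:rW} has norm $2\sqrt{\tau(\Gamma_W)}$. The triangle inequality and \eqref{eqn:energy} give the second claim.
\end{proof}

\subsection{Averaging}

Write $V=\Var(\nu)$.

\begin{prop}\label{prop:average}
For every integer $n\ge1$ and every $\theta>0$,
\[
\ell\le12(1+\theta)\tau+\Bigl[2\Bigl(1+\frac1n\Bigr)\kappa+4\Bigl(1+\frac1\theta\Bigr)\frac{(n-1)^2}n\Bigr]V .
\]
\end{prop}

\begin{proof}
Choose $p_1,\dots,p_n$ independently with law $\nu$. Apply Proposition \ref{prop:grounded} to $\Gamma_W$, grounded at $*$. A vertex $x\notin W$ keeps its valence, and $\val(x)-2\le K(\{x\})$. Since $K\ge0$, the first claim of Lemma \ref{lem:wire} gives
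\begin{equation}\label{eqn:random}
\ell\le12\tau(\Gamma_W)+2\kappa\int G_\rho(x,x)\,d\nu(x).
\end{equation}

The currents $Y_i=\A(\delta_{p_i}-\nu)$ are independent and centered, with $\E\|Y_i\|^2=V$. Let $\bar Y=\A(\rho-\nu)$ be their average. Then
\[
\int G_\rho(x,x)\,d\nu(x)=V+\|\bar Y\|^2,\qquad\sum_iG_\rho(p_i,p_i)=\sum_i\|Y_i-\bar Y\|^2 .
\]
These have expectations $(1+1/n)V$ and $(n-1)V$. Square the second claim of Lemma \ref{lem:wire}, using $(a+b)^2\le(1+\theta)a^2+(1+1/\theta)b^2$. Insert the result in \eqref{eqn:random} and take expectations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{big:phi}]
Take $n=9$ and $\theta=160/\kappa=80/(g-1)$. The bracket in Proposition \ref{prop:average} becomes
\[
\Bigl(\frac{20}9+\frac8{45}\Bigr)\kappa+\frac{256}9=\frac{12}5\kappa+\frac{256}9\le(1+\theta)\frac{12}5\kappa .
\]
Hence
\[
\ell\le\frac{12}5\cdot\frac{g+79}{g-1}\,(5\tau+\kappa V).
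\]
By Lemma \ref{lem:phi}, $\varphi+\ell/4\ge\frac{g-1}g(5\tau+\kappa V)$. Therefore
\[
\frac\varphi\ell\ge\frac5{12}\cdot\frac{(g-1)^2}{g(g+79)}-\frac14\ge\frac5{12}\Bigl(1-\frac{81}g\Bigr)-\frac14\ge\frac16-\frac{34}g .
\]

For the upper bound, join two vertices by $g+1$ edges of length one, and take $q=0$. Ground one of the two vertices. On each edge, Lemma \ref{lem:edge} gives $r(p,z)=t-gt^2/(g+1)$. It follows that
\[
\tau=\frac{g^2+3}{12(g+1)},\qquad V=\frac1{4(g+1)} .
\]
Lemma \ref{lem:phi} then gives $\varphi=g(g-1)/(6(g+1))$, while $\ell=g+1$.
\end{proof}

\section{Counting points}\label{sec:count}

We return to the curve $C$. The following computation is of a standard kind; compare \cite{Zh1,LSW}.

\begin{lem}\label{lem:global}
Let $P_1,\dots,P_s\in C(F)$ be distinct, and let $D$ have degree one. Then
\[
\frac{s+g-1}g\sum_i\hh(P_i-D)\ge\frac{s(s-1)}{4g(g-1)}\,\omega_a^2+\sum_v\sum_{i\ne j}G_v\bigl(x_v(P_i),x_v(P_j)\bigr).
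\]
\end{lem}

\begin{proof}
Let $z_i\in J(\bar F)\otimes\Q$ be the class of $P_i-\omega_a/(2g-2)$. Theorem \ref{thm:pairing}(1),(2) gives
\begin{align*}
(\omega_a,P_i)&=\frac{g-1}g\,\hh(z_i)+\frac{\omega_a^2}{4g(g-1)},\\
\hh(z_i-z_j)&=(\omega_a,P_i)+(\omega_a,P_j)+2(P_i,P_j).
\end{align*}
Let $\bar z$ be the mean of the $z_i$, and let $S=\sum_i\hh(z_i-\bar z)$. Then $\sum_{i\ne j}\hh(z_i-z_j)=2sS$. Also $S\le\sum_i\hh(z_i-z)$ for every $z$. In particular, $S\le\sum_i\hh(z_i)$ and $S\le\sum_i\hh(P_i-D)$.

Summing the second identity over $i\ne j$, we obtain
\[
sS\ge(s-1)\frac{g-1}g\,S+\frac{s(s-1)}{4g(g-1)}\,\omega_a^2+\sum_{i\ne j}(P_i,P_j).
\]
Since $s-(s-1)(g-1)/g=(s+g-1)/g$, the lemma follows from Theorem \ref{thm:pairing}(3).
\end{proof}

\begin{prop}\label{prop:mean}
If $P_1,\dots,P_s\in C(\bar F)$ are distinct and $s>N_g$, then
\[
\frac1s\sum_i\hh(P_i-D)\ge\frac{(s-1)(s-N_g)}{s(s+g-1)}\cdot\frac{\omega_a^2}{4g-4}.
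\]
\end{prop}

\begin{proof}
Extend $F$ so that the points are rational. Since $s>2g+1$, Corollary \ref{cor:elkies} applies at every place. Together with Theorem \ref{thm:hodge}, it shows that the double sum in Lemma \ref{lem:global} is at least
\[
-\frac{s-1}{2g}\Bigl(1+\frac1{4c_g}\Bigr)\varphi(C)\ge-\frac{(s-1)N_g}{4g(g-1)}\,\omega_a^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{big:torsion}]
Torsion points have height zero, and $\omega_a^2>0$ by Remark \ref{rem:positive}. So Proposition \ref{prop:mean} rules out more than $N_g$ of them.

For $g\ge4$, Theorem \ref{thm:cinkir} gives
\[
\frac{N_g}\epsilon\le9g+\frac{47}2+\frac{81}{2(g-1)}+\frac{18}{(g-1)^2}\le9g+39 .
\]
It also gives $N_2/\epsilon<39$ and $N_3/\epsilon<42$. Finally, Theorem \ref{big:phi} shows that $1+1/(4c_g)=5/2+O(1/g)$, whence $N_g=5\epsilon g+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{big:small}]
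Suppose that the set in question contains $s>N_g$ points. Proposition \ref{prop:mean} gives
\[
1-\eta\ge\frac{s-1}{s+g-1}\Bigl(1-\frac{N_g}s\Bigr)\ge\Bigl(1-\frac gs\Bigr)\Bigl(1-\frac{N_g}s\Bigr)\ge1-\frac{N_g+g}s .
\]
Hence $s\le(N_g+g)/\eta$.
\end{proof}

\begin{cor}\label{cor:complex}
Let $X$ be a smooth projective complex curve of genus $g\ge2$ with no model over $\bar\Q$. Then $X$ has at most $9g+39$ torsion points in any Abel--Jacobi embedding.
\end{cor}

\begin{proof}
Let $L\subset\mathbb C$ be an algebraically closed field of least transcendence degree $d$ over which $X$ has a model. Then $1\le d<\infty$. Choose an algebraically closed subfield $k\subset L$ of transcendence degree $d-1$. The model descends to a curve $C$ over a function field $F=k(B)$ with $\bar F=L$. It is non-isotrivial, by the minimality of $d$.

Suppose $P\ne Q$ are torsion points. The difference map $X\times X\to\operatorname{Jac}(X)$ has finite fibers away from the origin, and torsion points of the Jacobian are $L$-rational. So $P$ and $Q$ are $L$-rational. Now apply Theorem \ref{big:torsion}, with $D$ equal to one of the torsion points.
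\end{proof}

\section{Quantization}\label{sec:quant}

Suppose that $\Gamma$ is a tree. The average in Theorem \ref{thm:kirchhoff} then has a single term, and an integral $0$-chain generates an integral current. This improves on Corollary \ref{cor:elkies}.

\begin{lem}\label{lem:tree}
Let $\Gamma$ be a polarized tree of genus $g$, and let $s=2g+3$. For any points $x_1,\dots,x_s$,
\[
\sum_{i\ne j}G_\mu(x_i,x_j)\ge-\frac{g+2}g\,\varphi(\Gamma).
\]
\end{lem}

\begin{proof}
Make the points into vertices. Here $\mu=\frac1g\sum_xq(x)\delta_x$. For an edge $e$, let $S_e$ be a component of $\Gamma-e$ with $a_e:=\mu(S_e)\le\frac12$. Note that $ga_e$ is an integer. The current $\A(\delta_x-\mu)$ flowing along $e$ into $S_e$ is $1_{S_e}(x)-a_e$. Therefore, for vertices $x$ and $y$,
\[
G_\mu(x,y)=\sum_e\ell_e\,\bigl(1_{S_e}(x)-a_e\bigr)\bigl(1_{S_e}(y)-a_e\bigr).
\]
By \eqref{eqn:tau} we have $\tau=\ell/4$. So Lemma \ref{lem:phi} gives
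\begin{equation}\label{eqn:treephi}
\varphi=2g\sum_e\ell_e\,a_e(1-a_e).
\end{equation}

Fix $e$ and write $a=a_e$. Suppose that $n$ of the points lie in $S_e$, and set $d=n-sa$. The coefficient of $\ell_e$ in $\sum_{i\ne j}G_\mu(x_i,x_j)$ is
\begin{equation}\label{eqn:coeff}
d^2-n(1-a)^2-(s-n)a^2=d\,(d-1+2a)-sa(1-a).
\end{equation}
Since $2ga$ is an integer, we can write $n=2ga+1+m$ with $m\in\mathbb Z$. Then
\[
d\,(d-1+2a)=(m+1-3a)(m-a).
\]
If $m\ne0$, this is non-negative, because $0\le a\le\frac12$. If $m=0$, it equals $-a(1-3a)\ge-a(1-a)$. So \eqref{eqn:coeff} is at least $-(2g+4)a(1-a)$. Sum over $e$ and use \eqref{eqn:treephi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{big:quant}]
After a finite extension of $F$, the curve is semistable and $J$ has good reduction everywhere. Every $\Gamma_v$ is then a tree.

Suppose that there are $2g+3$ torsion points, which we may assume to be rational. Lemmas \ref{lem:global} and \ref{lem:tree}, followed by Theorem \ref{thm:hodge} with $\epsilon=1$, give
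\[
\frac{(2g+3)(2g+2)}{4g(g-1)}\,\omega_a^2\le\frac{g+2}g\,\varphi(C)\le\frac{(2g+4)(2g+1)}{4g(g-1)}\,\omega_a^2 .
\]
Since $\omega_a^2>0$, this says that $4g^2+10g+6\le4g^2+10g+4$, a contradiction.
\end{proof}

\section{The example}\label{sec:example}

It remains to prove Theorem \ref{big:ex}. We use the familiar construction of complete curves in a Satake compactification.

Let $A_g^*$ be the Satake compactification of the moduli space $A_g$ of principally polarized abelian varieties over $k$. It is projective, and the limit of a degenerating family is the abelian part of its semiabelian reduction \cite[Ch.~V]{FC}. Let $Z\subset A_g^*$ be the closure of the locus of hyperelliptic Jacobians. Then $\dim Z=2g-1$.

A point of $Z$ outside $A_g$ is the product of the Jacobians of the normalized components of a stable limit of hyperelliptic curves. Each such component is rational, elliptic or hyperelliptic, and their genera add up to at most $g-1$. The components of genus $h\ge1$ have at most $2h-1$ moduli. Hence
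\[
\dim(Z\setminus A_g)\le2g-3 .
\]

Intersect $Z$ with $2g-2$ general hyperplanes and take an irreducible component. This is a complete curve contained in $A_g$, whose generic point is the Jacobian of a smooth hyperelliptic curve. Over a finite extension $F$ of its function field, we obtain a hyperelliptic curve $C$ of genus $g$. The moduli point of $J$ is non-constant, so $C$ is non-isotrivial. That point never leaves $A_g$, so $J$ has potentially good reduction everywhere.

Take $D$ to be a Weierstrass point. All $2g+2$ Weierstrass points are torsion points, and by Theorem \ref{big:quant} there are no others. \qed

\begin{rem}
The Weierstrass points also explain the narrow margin in \S\ref{sec:quant}. For these points $s=2g+2$ and $n=2ga+1$, so the term $d(d-1+2a)$ in \eqref{eqn:coeff} vanishes. The sum of the Green functions is then $-\frac{g+1}g\varphi(C)$, and Lemma \ref{lem:global} becomes precisely the reverse of the inequality in Theorem \ref{thm:hodge}. Both are therefore equalities for these curves.
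\end{rem}

\end{document}
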